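\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath}
\usepackage[margin=3 cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title[The Toda flow of quasi-periodic Jacobi operators]{Positive Lyapunov exponents and the Toda flow of quasi-periodic Jacobi operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Toda flow of an analytic quasi-periodic Jacobi operator with Diophantine frequencies and positive Lyapunov exponent is not recurrent, and hence not almost periodic in time. This disproves the Toda version of Deift's conjecture for analytic data, for instance for the almost Mathieu operator at every coupling $|\lambda|>1$.
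\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long time behavior of quasi-periodic Jacobi operators (QPJ) under the Toda flow. Throughout, $\alpha\in\R^d$ is \emph{Diophantine}, i.e. $\dist(k\cdot\alpha,\Z)\geq C^{-1}|k|^{-C}$ for some $C$ and all $k\in\Z^d\setminus\{0\}$, and $c,v:\T^d\to\R$ are real analytic with $c>0$. The associated QPJ acts on $l^2(\Z)$ by
\begin{equation}\label{eq_op}
[H_xu]_n=c_{n-1}u_{n-1}+c_nu_{n+1}+v_nu_n,\qquad c_n=c(x+n\alpha),\quad v_n=v(x+n\alpha).
\end{equation}
We write $\Sigma$ for its spectrum and $\nu$ for its density of states measure, whose support is $\Sigma$. The \emph{Lyapunov exponent} (LE) is given by the Thouless formula
\begin{equation}\label{eq_thouless}
L(E)=\int\log|E-E'|\ud\nu(E')-\zeta,\qquad \zeta:=\int_{\T^d}\log c(x)\ud x .
\end{equation}

The \emph{Toda lattice} is the system
\begin{equation}\label{eq_toda}
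\dot c_n=c_n(v_{n+1}-v_n),\qquad \dot v_n=2(c_n^2-c_{n-1}^2).
\end{equation}
Bounded data have a unique global bounded solution, and the corresponding Jacobi operators are all unitarily equivalent \cite[Ch.~12]{Teschl}. By uniqueness, the solution $H_x(t)$ starting from (\ref{eq_op}) is a QPJ at each time, with continuous sampling functions $c(\cdot,t)$ and $v(\cdot,t)$. Both $\nu$ and $\zeta$ are conserved.

Deift \cite{Deift} conjectured that almost periodic data for the KdV equation produce solutions which are almost periodic in time. The Toda version of the conjecture asserts that $t\mapsto H_x(t)$ is almost periodic in operator norm. Binder, Damanik, Goldstein and Lukic \cite{BDGL} proved the conjecture for KdV with small analytic Diophantine data. For the Toda lattice it holds for reflectionless data with sufficiently thick spectrum \cite{VY,BDLV}. Leguil, You, Zhao and Zhou \cite{LYZZ} established it for subcritical one-frequency Schr\"odinger data at every Diophantine frequency. In the negative direction, Chapouto, Killip and Vi\c san \cite{CKV} found a KdV solution which loses almost periodicity in space; its initial value is rough. A program for a counterexample based on inverse spectral theory was proposed in \cite{DLVY}. We are not aware of an earlier counterexample with analytic data and Diophantine frequencies, for either equation.

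The positive results all concern operators with absolutely continuous spectrum. By Marx's extension \cite{Marx} of Johnson's theorem, $\Sigma$ is the set of energies at which the Jacobi cocycle has no dominated splitting. The opposite regime, $L>0$ on $\Sigma$, is therefore the one in which the cocycle is non-uniformly hyperbolic on the spectrum. We show that the conjecture fails for \emph{every} operator in this regime.

\begin{theorem}\label{thm_main}
Let $\alpha\in\R^d$ be Diophantine and let $c>0$ and $v$ be real analytic on $\T^d$. Suppose that $L(E)>0$ for all $E\in\Sigma$. Then the curve
\[
t\longmapsto\big(\log c(\cdot,t),\,v(\cdot,t)\big)\in L^1(\T^d)\times L^1(\T^d)
\]
has no limit point as $|t|\to\infty$. In particular, for every $x\in\T^d$,
\begin{equation}\label{eq_noreturn}
\liminf_{|t|\to\infty}\Vert H_x(t)-H_x\Vert>0 ,
\end{equation}
and $t\mapsto H_x(t)$ is not almost periodic.
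\end{theorem}

For the almost Mathieu operator one has $L\geq\log|\lambda|$ \cite{Herman}. Together with \cite{LYZZ}, which covers $|\lambda|<1$, we find that the metal-insulator transition is also a transition for the Toda flow.

\begin{corollary}
Let $\alpha\in\R$ be Diophantine and $|\lambda|\neq1$. The solution of (\ref{eq_toda}) with $c_n(0)=1$ and $v_n(0)=2\lambda\cos2\pi(x+n\alpha)$ is almost periodic in time if and only if $|\lambda|<1$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] Since $H^s(\T^d)$ embeds compactly in $L^1(\T^d)$, the $H^s$-norm of $(\log c,v)(\cdot,t)$ tends to infinity for every $s>0$.
\item[(ii)] The hypothesis holds for $c\equiv1$ and $v=\lambda v_0$ whenever $v_0$ is non-constant and $|\lambda|$ is large \cite{SS,BG}.
\item[(iii)] For singular QPJ, where $c\not\equiv0$ has a zero, (\ref{eq_noreturn}) is elementary. For some $x$ and $n$ one has $c_{n-1}=0\neq c_n$ at all times, so that $v_n$ is strictly increasing.
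\item[(iv)] We do not treat the KdV equation, Liouville frequencies, or data for which $L$ vanishes somewhere on $\Sigma$, such as $|\lambda|=1$.
\end{itemize}
\end{remark}

The mechanism is shearing. A localized eigenvector behaves like a soliton, whose velocity we show to be a monotone function of its energy. Changing $x$ by $1/t$ changes the energy by about $1/t$, and hence the position at time $t$ by an amount of order one. The difficulty is that this displacement might be invisible in $H_x(t)$, because solitons of nearly equal energy can exchange roles. We exclude this using a convexity property of the tau functions.

Several ideas are borrowed. Approximating a tau function by its largest term goes back to Lax and Levermore \cite{LL}; see \cite{DM} for the Toda lattice. The velocity equation (\ref{eq_rho}) is a form of the one known for soliton gases and in generalized hydrodynamics \cite{El,Doyon}. For random data in thermal equilibrium it was justified by Aggarwal \cite{Aggarwal}, who also uses localization centers as soliton positions. The convexity is an instance of Kingman's observation \cite{Kingman} on matrices with log-convex entries.

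The paper is organized as follows. Sec.~\ref{sec_model} introduces a finite model for $H_x$ and describes its eigenvectors at time zero. Sec.~\ref{sec_convex} shows that, if a limit point exists, the orthogonal matrix implementing the flow has $x$-derivative $o(t)$. Sec.~\ref{sec_shear} is the core of the article and computes the part of this derivative which is linear in $t$. The two results are played against each other in Sec.~\ref{sec_end}.

\section{Jacobi cocycles and a finite model}\label{sec_model}

From now on the hypotheses of Theorem \ref{thm_main} are in force. The letter $C$ denotes constants which depend only on $\alpha$, $c$ and $v$.

\subsection{Known facts}
For a solution of $H_xu=Eu$, the vectors $U_n=(u_n,c_{n-1}u_{n-1})$ are propagated by the unimodular cocycle
\[
B^E(x)=\frac1{c(x)}\begin{pmatrix}E-v(x)&-1\\ c(x)^2&0\end{pmatrix},\qquad B^E_n(x)=B^E(x+(n-1)\alpha)\cdots B^E(x),
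\]
whose LE is $L(E)$. Off $\Sigma$ the cocycle is dominated \cite{Marx}, so $L>0$ on all of $\C$. Let $\mathcal E=[-\Vert H_x\Vert-1,\Vert H_x\Vert+1]$.

We use three standard estimates. There is $\sigma\in(0,1)$ such that
\begin{equation}\label{eq_holder}
\nu([E-\eta,E+\eta])\leq C\exp(-|\log\eta|^\sigma),\qquad 0<\eta<1,
\end{equation}
and such that for every $\epsilon>0$ and all large $n$, uniformly in $E\in\mathcal E$,
\begin{equation}\label{eq_ldt}
\sup_x\Vert B_n^E(x)\Vert\leq e^{n(L(E)+\epsilon)},\qquad
\big|\{x:\Vert B_n^E(x)\Vert<e^{n(L(E)-\epsilon)}\}\big|\leq e^{-n^\sigma}.
\end{equation}
For the large deviation estimate and the weak H\"older continuity of a positive LE, which gives (\ref{eq_holder}) through (\ref{eq_thouless}), see \cite{BG,GS,Bourgain} in the Schr\"odinger case and \cite{DK} for general analytic cocycles. The uniform upper bound follows from \cite{Furman} and the continuity of $L$. By (\ref{eq_holder}), the map $z\mapsto\log|z-\cdot|$ is continuous from $\C$ to $L^2(\nu)$. We put $L_0:=\min_\C L>0$.

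The Diophantine condition has the following familiar consequences. Birkhoff averages of length $n$ of a $1$-Lipschitz function differ from its mean by at most $Cn^{-1/C}$. Orbit segments of length $C\eta^{-C}$ are $\eta$-dense. Birkhoff sums of an analytic function with mean zero are bounded.

\subsection{The model}
Let $N$ be large. Approximate $c$ and $v$ within $N^{-3}$ in $\mathcal C^2$ by real trigonometric polynomials $\hat c$ and $\hat v$ of degree at most $C\log N$. Let $J=J(x,\omega)$ be the Jacobi matrix on $[1,N]$ with entries
\[
\hat c(x+n\alpha),\qquad \hat v(x+n\alpha)+N^{-3}\omega_n .
\]
Here $x\in\T^d$ and $\omega_1,\dots,\omega_N\in[0,1]$ are independent and uniformly distributed. The random term separates the eigenvalues. We will see in Sec.~\ref{sec_convex} that it is too small to affect the flow.

Let $\Omega$ be the event that, for every interval $I\subseteq[1,N]$, the eigenvalues of the restriction $J_I$ are $N^{-20}$-separated. By Minami's estimate \cite{Minami,CGK}, which allows an arbitrary self-adjoint background, $J_I$ has two eigenvalues in a given interval of length $\eta$ with probability at most $C(N^4\eta)^2$. A union bound gives $\mathbb P(\Omega^c)\leq CN^{-10}$.

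A quantity is called \emph{negligible} if it is $O(N^{-A})$ for every $A$. All asymptotic statements made on $\Omega$ are uniform on $\Omega$. The basic length scale is
\[
\ell:=\exp\big((\log N)^{\sigma/2}\big).
\]
It exceeds every power of $\log N$, while $\ell^C=N^{o(1)}$.

\begin{lemma}\label{lem_loc}
On $\Omega$, the eigenvalues $E_j$ and the real normalized eigenvectors $\varphi_j$ of $J$ can be numbered by $1\leq j\leq N$ so that $\varphi_j(n)$ is negligible for $|n-j|>\ell$.
\end{lemma}

\begin{proof}
Let $J\varphi=E\varphi$ with $\Vert\varphi\Vert=1$, and let $n_0=\lfloor\epsilon_0\log\ell\rfloor$ for a small constant $\epsilon_0$. Call $y\in\T^d$ good if $\Vert B^E_{2n_0}(y-n_0\alpha)\Vert\geq e^{2n_0(L(E)-L_0/10)}$. For $P,P'\in SL(2,\R)$ and a unit vector $U$ one has
\[
\Vert PP'^{-1}\Vert\leq\Vert PU\Vert\,\Vert P'\Vert+\Vert P\Vert\,\Vert P'U\Vert .
\]
Take $P=B^E_{n_0}(y)$ and $P'=B^E_{n_0}(y-n_0\alpha)^{-1}$ with $y$ good. The upper bound in (\ref{eq_ldt}) gives $\max(\Vert PU\Vert,\Vert P'U\Vert)\geq4$. With $2$ in place of $4$, this survives perturbations of the coefficients of size $e^{-Cn_0}$, which is much larger than $N^{-3}$. So if $x+n\alpha$ is within $e^{-Cn_0}$ of a good point, the vectors formed from $\varphi$ satisfy $\Vert U_n\Vert\leq\frac12\max\Vert U_{n\pm n_0}\Vert$.

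By (\ref{eq_ldt}) there is $y$ such that $y+kn_0\alpha$ is good for all $|k|\leq\log^2N$. If $\epsilon_0$ is small, the middle half of each interval of length $\ell/20$ in $[1,N]$ contains an $n$ with $x+n\alpha$ within $e^{-Cn_0}$ of $y$. Iterating the last inequality shows that $U_n$ is negligible at such $n$.

Cut $\varphi$ at these sites into pieces of length at most $\ell/10$. The largest piece $\varphi'$ has norm at least $N^{-1/2}$, and $(J-E)\varphi'$ is negligible. Since the eigenvalues are separated, $\varphi-\varphi'/\Vert\varphi'\Vert$ is negligible. Order the eigenvectors by the left endpoints $n_j$ of their largest pieces. Up to negligible errors, the first $j$ of them live on $[1,n_j+\ell/10]$ and the last $N-j+1$ on $[n_j,N]$. Orthonormality gives $n_j-1\leq j\leq n_j+\ell/10+1$.
\end{proof}

It follows that for every interval $I\subseteq[1,N]$, in trace norm,
\begin{equation}\label{eq_trace}
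\Big\Vert\sum_{k\in I}\varphi_k\varphi_k^T-1_I\Big\Vert_1\leq C\ell .
\end{equation}
We call $j$ a \emph{bulk} index if $2\ell<j<N-2\ell$. In this case $\varphi_j$ is an approximate eigenvector of $H_x$, so $\dist(E_j,\Sigma)\leq CN^{-3}$.

Let $\partial$ denote any one of the partial derivatives in $x$. When differentiating, we keep labels fixed and follow the simple eigenvalues analytically. Put
\[
X=\partial J,\qquad g_j=\partial E_j=\langle\varphi_j,X\varphi_j\rangle,\qquad r_{jk}=\partial\log|E_j-E_k|=\frac{g_j-g_k}{E_j-E_k}.
\]
Note that $|g_j|\leq C$.

\begin{lemma}\label{lem_law}
There is $\ell_1=\ell^{C_1}$, with $C_1\geq3$, such that on $\Omega$ every interval $I\subseteq[1,N]$ with $|I|\geq\ell_1$ satisfies
\begin{equation}\label{eq_law}
\sup_E\Big|\frac{\#\{k\in I:E_k\leq E\}}{|I|}-\nu((-\infty,E])\Big|\leq(\log N)^{-5}.
\end{equation}
Moreover, $\sum_{k\in I}g_kf(E_k)=o(N)$ for each continuous $f$, uniformly in $I$.
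\end{lemma}

\begin{proof}
Let $f$ be a polynomial of degree at most $\ell^2$ with $|f|\leq2$ on $\mathcal E$. Expanding in Chebyshev polynomials gives $\Vert f(A)-f(A')\Vert\leq C\ell^6\Vert A-A'\Vert$ for self-adjoint $A,A'$ with spectra in $\mathcal E$. Hence $y\mapsto f(H_y)_{00}$ is $C\ell^6$-Lipschitz, and its value at $x+n\alpha$ is $f(J)_{nn}+O(1/N)$ unless $n$ is within $\ell^2$ of an endpoint. By (\ref{eq_trace}) and equidistribution,
\[
\sum_{k\in I}f(E_k)=|I|\Big(\int f\ud\nu+O(1/\ell)\Big)
\]
if $C_1$ is large. By Jackson's theorem the same holds for $\ell$-Lipschitz $f$ with values in $[0,1]$. Squeezing the indicator of a half-line between two such functions and using (\ref{eq_holder}) proves (\ref{eq_law}).

For the last claim we may take $f=F'$ with a fixed polynomial $F$. As above, the sum equals $|I|\int(\partial H_y\,F'(H_y))_{00}\ud y+o(N)$. By cyclicity of the trace per unit volume, the integral equals $\int\partial F(H_y)_{00}\ud y=0$.
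\end{proof}

Let $\kappa(\eta)=(\log(2+1/\eta))^{-4}$. From (\ref{eq_holder}) and (\ref{eq_law}) we obtain on $\Omega$, for all intervals $I$,
\begin{gather}
\#\{k\in I:|E_k-E|\leq\eta\}\leq C(|I|+\ell_1)\kappa(\eta)\qquad(\eta\geq N^{-20}),\label{eq_count}\\
\sum_{k\in I:\ 0<|E_k-E_j|\leq\eta}\big|\log|E_j-E_k|\big|\leq C(|I|+\ell_1)|\log\eta|^{-2}\qquad(\eta\leq1/2),\label{eq_near}\\
\sum_{k\in I\setminus\{j\}}\log|E_j-E_k|=|I|\big(L(E_j)+\zeta+o(1)\big)\qquad(|I|\geq\ell_1).\label{eq_pot}
\end{gather}
Indeed, (\ref{eq_near}) follows from (\ref{eq_count}) by dyadic summation. For (\ref{eq_pot}), truncate the logarithm at $-20\log N$; the truncated function has variation at most $C\log N$ on $\mathcal E$.

\subsection{Dependence on the phase}
Set $\ell_2=\ell\ell_1$ and
\[
b_j=\log|\varphi_j(1)|+\sum_{k<j}\log|E_j-E_k|,\qquad
V_j=\Vert\partial\varphi_j\Vert+\sum_{0<|k-j|\leq\ell_2}|r_{jk}|+|\partial b_j| .
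\]

\begin{lemma}\label{lem_deriv}
On $\Omega$ one has $b_j=j\zeta+O(\ell^2)$ and $V_j\leq N^C$. Moreover, $\Ex[1_\Omega V_j]\leq\ell^C$.
\end{lemma}

\begin{proof}
We begin with the first two terms of $V_j$. One has
\begin{equation}\label{eq_gamma}
\partial\varphi_j=\sum_{k\neq j}\Gamma_{kj}\varphi_k,\qquad\Gamma_{kj}=\frac{\langle\varphi_k,X\varphi_j\rangle}{E_j-E_k},
\end{equation}
so both terms are at most $N^C$ on $\Omega$, and $\Gamma_{kj}$ is negligible for $|k-j|>2\ell+1$. Let $I=[j-2\ell_2,j+2\ell_2]\cap[1,N]$, and let $(e_a,u_a)$ be the eigenpairs of $J_I$. On $\Omega$, each $(E_k,\varphi_k)$ with $|k-j|\leq\ell_2$ is negligibly close to one of the $(e_a,\pm u_a)$. Hence $\Gamma_{kj}$ and $r_{jk}$ are negligibly close to the corresponding quantities for $J_I$. The two terms are thus bounded by
\begin{equation}\label{eq_box}
1+\sum_a\Vert\partial u_a\Vert+\sum_{a\neq a'}\big|\partial\log|e_a-e_{a'}|\big|\,1_{\{|e_a-e_{a'}|\geq N^{-20}\}} .
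\end{equation}

Fix $\omega$ and all coordinates of $x$ except the coordinate $x_p$ being differentiated. Since $J_I$ has simple spectrum, $e_a-e_{a'}$ and $u_a(n)$ are real analytic in $x_p$. Moreover, $u_a(n)^2$ is a principal minor of $e_a-J_I$ divided by the derivative of the characteristic polynomial at $e_a$. Taking resultants, we see that $e_a-e_{a'}$ and $u_a(n)$ are algebraic functions of $\tan\pi x_p$ of degree at most $\ell^C$. Each is therefore constant or takes every value at most $\ell^C$ times. So the integral of (\ref{eq_box}) over $x_p$ is at most $\ell^C$.

We turn to $b_j$. For $|S|=m$ let $p_m(S)=\det(\varphi_k(n))_{k\in S,\,n\leq m}$. Then $p_m(S)^2$ is a probability distribution, under which $k\in S$ has probability $\sum_{n\leq m}\varphi_k(n)^2$. The ratio $\varphi_k(n)/\varphi_k(1)$ is a polynomial of degree $n-1$ in $E_k$, so Vandermonde's formula gives, for $j\notin S$,
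\begin{equation}\label{eq_q}
q(S):=\Big|\frac{p_{m+1}(S\cup\{j\})}{p_m(S)}\Big|=\frac{|\varphi_j(1)|\prod_{k\in S}|E_j-E_k|}{\prod_{n\leq m}\hat c(x+n\alpha)} .
\end{equation}
Choose $m$ with $|m+1-j|\leq\ell$ and $|\varphi_j(m+1)|\geq2/\ell$. Give each $S\not\ni j$ the weight $\pi(S)=|p_m(S)p_{m+1}(S\cup\{j\})|$. Expanding
\[
\varphi_j(m+1)=\langle\delta_1\wedge\dots\wedge\delta_m\wedge\varphi_j,\ \delta_1\wedge\dots\wedge\delta_{m+1}\rangle
\]
in the eigenbasis shows that $\sum\pi(S)\geq2/\ell$. By Lemma \ref{lem_loc} and the Cauchy--Schwarz inequality, the sets which differ from $[1,j)$ outside $[j-3\ell,j+3\ell]$ have negligible total weight. Furthermore,
\[
\sum\pi\,(q+q^{-1})\leq2,\qquad\sum\pi\,|\partial\log q|\leq\Vert\partial p_m\Vert_2+\Vert\partial p_{m+1}\Vert_2=:Y .
\]
Hence some $S$ agreeing with $[1,j)$ outside $[j-3\ell,j+3\ell]$ satisfies $q^{\pm1}\leq3\ell$ and $|\partial\log q|\leq3\ell Y$.

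The norm $\Vert\partial p_m\Vert_2$ is the Hilbert--Schmidt norm of $1_{(m,N]}\big(\sum_k\varphi_k\,\partial\varphi_k^T\big)1_{[1,m]}$. By Lemma \ref{lem_loc} and (\ref{eq_gamma}), $Y\leq1+2\sum_{|k-j|\leq6\ell}\Vert\partial\varphi_k\Vert$. By (\ref{eq_q}), $b_j$ is the sum of $\log q(S)$, of $\sum_{n\leq m}\log\hat c(x+n\alpha)$, and of terms $\pm\log|E_j-E_k|$ with $0<|k-j|\leq3\ell$. The Birkhoff sum equals $m\zeta+O(1)$ and has bounded derivative. The claims on $b_j$ and $\partial b_j$ now follow from the first part of the proof.
\end{proof}

Next we show that the eigenvalues do move with the phase. Related non-flatness statements appear in \cite{Bourgain,GS2}; we need a bound which is uniform in $N$. Let $I_1=[N/3,2N/3]$.

\begin{prop}\label{prop_drude}
The numbers $\mathcal D_N:=\Ex\big[1_\Omega|I_1|^{-1}\sum_{j\in I_1}|\nabla_xE_j|^2\big]$ have a positive limit.
\end{prop}

\begin{proof}
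For $1\leq T\leq\sqrt N$ let $k_T$ be the Gaussian density with Fourier transform $e^{-T^2u^2}$, and let $\mathcal A=\int Xe^{isJ}Xe^{-isJ}k_T(s)\ud s$. By (\ref{eq_gamma}),
\[
\langle\varphi_j,\mathcal A\varphi_j\rangle=\sum_k\langle\varphi_k,X\varphi_j\rangle^2e^{-T^2(E_k-E_j)^2}=g_j^2+O(\Vert\partial\varphi_j\Vert/T).
\]
For $n\in I_1$, finite speed of propagation shows that $\mathcal A_{nn}$ differs by $O(1/N)$ from the same expression for $H_x$. The mean of the latter depends on neither $n$ nor $N$. Sum over the $d$ directions and use (\ref{eq_trace}) and Lemma \ref{lem_deriv}. It follows that $\mathcal D_N$ is within $\ell^C/T$ of a number depending only on $T$. Taking $T=\sqrt N$ gives $|\mathcal D_N-\mathcal D_{N'}|\leq N^{-1/4}$ for $N\leq N'\leq N^2$. Thus $\mathcal D_N=\mathcal D+O(N^{-1/4})$ for some $\mathcal D\geq0$.

Suppose $\mathcal D=0$. Put $\eta=N^{-1/8}$ and consider the probability densities
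\[
f_n(x;E)=\pi^{-1}\im(J-E-i\eta)^{-1}_{nn}
\]
as elements of $L^1(\mathrm dE)$. One always has $\Vert\partial f_n\Vert\leq C/\eta$, and also
\[
\Vert\partial f_n\Vert\leq\sum_j\big(2|\varphi_j(n)\,\partial\varphi_j(n)|+\varphi_j(n)^2|g_j|/\eta\big).
\]
Average over $n\in[2N/5,3N/5]$. By Lemmas \ref{lem_loc} and \ref{lem_deriv} and the bound $\mathcal D_N\leq C\eta^2$, we can fix $n$ and $\omega$ so that $\int\Vert\nabla_xf_n\Vert\ud x\leq\ell^C$, while $(x,\omega)\in\Omega$ for a set of $x$ of measure at least $1/2$. Apply Poincar\'e's inequality on a grid of small cubes. We obtain a cube $\mathcal Q$ of volume at least $\ell^{-C}$ and a point $y\in\mathcal Q$, with $(y,\omega)\in\Omega$, such that the average of $\Vert f_n(x)-f_n(y)\Vert$ over $x\in\mathcal Q$ is at most $1/10$.

By Lemma \ref{lem_loc}, $f_n(y)$ gives mass at least $3/5$ to a union of at most $2\ell+1$ intervals of length $4\eta$. So $\int f_n(x)\ud x$ gives this union mass at least $\ell^{-C}/2$. But $\int f_n(x)\ud x$ is the Poisson integral of $\nu$ at height $\eta$, up to a pointwise error $O(N^{-2})$. By (\ref{eq_holder}) the mass is at most $C\ell\exp(-(\log N)^\sigma/C)$. This contradicts the definition of $\ell$ when $N$ is large.
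\end{proof}

\section{Convexity of the tau functions}\label{sec_convex}

For a large time $t$ we take $N=\lceil\Lambda t\rceil$, where $\Lambda$ is a large constant depending only on $\alpha,c,v$. Let $J(s)$ be the solution of (\ref{eq_toda}) on $[1,N]$ with $c_0=c_N=0$ and $J(0)=J$. From now on $c_n(s)$ and $v_n(s)$ denote the entries of $J(s)$.

We recall the classical solution \cite{Symes}. Factor $e^{sJ}=QR$, with $Q$ orthogonal and $R$ upper triangular with positive diagonal. Then $J(s)=Q^TJQ=RJR^{-1}$. Let $F_m(s)=\log\det(e^{2sJ})_{[1,m]}$ be the logarithm of the $m$-th \emph{tau function}. Then
\begin{equation}\label{eq_tau}
2\log\frac{c_m(s)}{c_m(0)}=F_{m+1}-2F_m+F_{m-1},\qquad2\int_0^sv_m=F_m-F_{m-1}.
\end{equation}
The antisymmetric matrix $K(s):=Q^T\partial Q$ satisfies
\begin{equation}\label{eq_lin}
\partial J(s)=Q^TXQ+[J(s),K(s)].
\end{equation}

\begin{lemma}\label{lem_convex}
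As a function of the initial data $a=(\log c_n(0),v_n(0))_n$, $F_m(s)$ is convex for $s>0$. On data with entries $c_n(0),|v_n(0)|\leq C$, its gradient has $l^1$-norm at most $CsN$. For $0<s\leq t+1$,
\begin{equation}\label{eq_tight}
\Ex|\partial^2F_m(s)|\leq Ct^2,\qquad\Ex\sum_{n,n'}|n-n'|\,K_{nn'}(s)^2\leq CNt^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi=e^{sJ}\delta_1\wedge\dots\wedge e^{sJ}\delta_m$, so that $F_m=\log\Vert\Psi\Vert^2$. In the standard basis of the exterior power, the generator of $\bigwedge^me^{sJ}$ has diagonal entries $\sum_{n\in S}v_n(0)$. Its non-zero off-diagonal entries are the positive numbers $c_n(0)$, because a jump to a neighboring site preserves the order of the factors. By the Lie product formula, each component $\Psi_S>0$ is a limit of sums of exponentials of non-decreasing affine functions of $a$. So $\log\Psi_S$ and $F_m$ are convex and non-decreasing in each variable.

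The derivatives of $F_m$ in the variables $v_n(0)$ add up to $2sm$. Since $F_m$ depends only on $sJ$, the remaining derivatives add up to $s\dot F_m-\sum_nv_n(0)\,\partial F_m/\partial v_n(0)\leq Csm$. This bounds the gradient.

Differentiate $F_m=\log\sum_S\exp(2\log\Psi_S)$ twice along a line in $a$-space. By convexity of $\log\Psi_S$, the result is at least four times the variance of $(\log\Psi_S)'$ under the distribution $\Psi_S^2/\Vert\Psi\Vert^2$. This variance is the squared speed of the unit vector $\Psi/\Vert\Psi\Vert=Q\delta_1\wedge\dots\wedge Q\delta_m$. Since $\Vert\partial^2a\Vert_\infty\leq C$, the chain rule yields
\[
\partial^2F_m\geq4\sum_{n\leq m<n'}K_{n'n}^2-Ct^2 .
\]
The left side has mean zero in $x$. This proves the first bound in (\ref{eq_tight}), and summing over $m$ proves the second.
\end{proof}

We can now compare the model with the true solution. Iterating the integral form of (\ref{eq_toda}) shows the following. If the data of two bounded solutions differ by at most $\epsilon$ on $[n-r,n+r]$, then at site $n$ and time $s$ the solutions differ by at most
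\begin{equation}\label{eq_speed}
\epsilon e^{Cs}+C(Cs)^r/r!\,.
\end{equation}
So for large $\Lambda$, restricting $H_x$ to $[1,N]$ has a negligible effect on the sites $n\in[N/5,4N/5]$ up to time $t+2$. Passing from this restriction to $J$ changes each $F_m$ by $O(1/N)$, by Lemma \ref{lem_convex}. By (\ref{eq_tau}), it changes $c_n(s)$ and $\int_0^sv_n$ by $O(1/N)$. As $\dot v_n$ is bounded, we conclude that, uniformly for these $n$ and $s\leq t+1$,
\begin{equation}\label{eq_approx}
c_n(s)=c(x+n\alpha,s)+o(1),\qquad v_n(s)=v(x+n\alpha,s)+o(1).
\end{equation}

Assume, in order to reach a contradiction, that along some sequence $t\to+\infty$
\begin{equation}\label{eq_assume}
(\log c(\cdot,t),v(\cdot,t))\to(\log c^*,v^*)\quad\text{in }L^1 .
\end{equation}
Let $H^*_y$ be the ergodic Jacobi operator with the bounded sampling functions $c^*$ and $v^*$. Its density of states is $\nu$, and $\int\log c^*=\zeta$. In particular $c^*>0$ a.e.

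For a.e. $y$, $H_y^*$ has no absolutely continuous spectrum. If $\operatorname{ess\,inf}c^*=0$, this is Dombrowski's theorem \cite{Dombrowski}. Otherwise its LE equals $L>0$ by (\ref{eq_thouless}), and the Ishii--Pastur theorem applies \cite[Ch.~5]{Teschl}. The singular spectrum of a Jacobi operator with non-zero off-diagonal entries is simple, by the theorem of Kac and Gilbert \cite{Simon}. Thus $H^*_y$ has simple spectrum for a.e. $y$.

Let $m$ be uniformly distributed on the integers in $I_0:=[N/4,3N/4]$, independently of $(x,\omega)$. Convergence in probability refers to $(x,\omega,m)$. By (\ref{eq_approx}), the entries of $J(t)$ at any fixed distance from $m$ differ from those of $H^*_{x}$ by $o(1)$ in probability.

\begin{prop}\label{prop_slow}
Under assumption (\ref{eq_assume}), $\Vert K(t)\delta_m\Vert/t\to0$ in probability.
\end{prop}

\begin{proof}
Let $e$ be the direction of $\partial$. Suppose $f$ satisfies $\Ex|\partial^2f|\leq Ct^2$, and $f-f^*(x+m\alpha)\to0$ in probability for a fixed measurable $f^*$. For $\epsilon>0$,
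\[
\Ex\Big|\frac{\partial f(x)}t-\frac{f(x+\epsilon e/t)-f(x)}\epsilon\Big|\leq C\epsilon ,
\]
and the difference quotient tends to zero in probability. Hence $\partial f/t\to0$ in probability.

By (\ref{eq_speed}), the sampling functions at time $t+s$ converge in measure for each $s\in[0,1]$, and the limit of $c(\cdot,t+s)$ is positive a.e. By (\ref{eq_tau}), (\ref{eq_tight}) and (\ref{eq_approx}), the above observation applies to $f=\log c_m(t+s)$ and to $f=\int_t^{t+1}v_m$. Moreover, $\partial c_m(t+s)/t$ is bounded in $L^2$ by (\ref{eq_lin}) and (\ref{eq_tight}), so it tends to zero in $L^1$. Differentiating
\[
v_m(t)=\int_t^{t+1}v_m-2\int_0^1(1-s)(c_m^2-c_{m-1}^2)(t+s)\ud s
\]
shows that $\partial v_m(t)/t\to0$ in probability as well. By (\ref{eq_lin}), each entry of $[J(t),K(t)]/t$ at a fixed position relative to $(m,m)$ tends to zero in probability.

Shift $m$ to the origin. By (\ref{eq_tight}), the laws of the shifted pairs $(J(t),K(t)/t)$ are tight for entrywise convergence. Let $(H,\mathcal K)$ be a limit in law. Almost surely, $H$ has simple spectrum, $\mathcal K$ is antisymmetric with square summable columns, and $\mathcal KH=H\mathcal K$ entrywise.

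In a real spectral representation of $H$, let $u_n$ and $k_n$ be the functions representing $\delta_n$ and $\mathcal K\delta_n$. For all real polynomials $p$ one has $\langle p(H)\delta_i,\mathcal K\delta_n\rangle=-\langle p(H)\mathcal K\delta_i,\delta_n\rangle$. Hence $u_ik_n=-k_iu_n$ a.e. Taking $n=i$ gives $u_ik_i=0$, and then $u_i^2k_n=0$ for all $i,n$. At almost every point some $u_i$ is non-zero, so $\mathcal K=0$.

Thus $K_{m+i,m}(t)/t\to0$ in probability for each $i$. The sum of their squares over $|i|>r$ has expectation at most $C/r$ by (\ref{eq_tight}), which finishes the proof.
\end{proof}

\section{Shearing on the spectrum}\label{sec_shear}

This section does not use assumption (\ref{eq_assume}).

\subsection{The effective velocity}
On the real functions in $L^2(\nu)$ with mean zero, consider the bounded quadratic form
\begin{equation}\label{eq_form}
\int Lf^2\ud\nu-\iint\log|E-E'|\,f(E)f(E')\ud\nu(E)\ud\nu(E').
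\end{equation}
It is at least $L_0\Vert f\Vert^2$, since a signed measure of total mass zero has non-negative logarithmic energy. By the Lax--Milgram lemma there are $\rho\in L^2(\nu)$ with $\int\rho\ud\nu=0$ and a constant $c_\rho$ such that
\begin{equation}\label{eq_rho}
L(z)\rho(z)=\re z+\int\log|z-E'|\,\rho(E')\ud\nu(E')+c_\rho
\end{equation}
for $\nu$-a.e. $z$. We use (\ref{eq_rho}) to define $\rho$ as a continuous function on $\C$, and we require $\Lambda>12\max_{\mathcal E}|\rho|$.

\subsection{The dominant minor}
We work on $\Omega$ and fix $m\in I_0$; all estimates are uniform in $m$. The eigenvectors of $J(t)$ are $\psi_j=Q^T\varphi_j$. The vectors $w_n=(\psi_j(n))_j$ form an orthonormal basis of $\R^N$. Since the first $m$ columns of $Q$ and of $e^{tJ}$ have the same span,
\[
W_m:=\mathrm{Span}\{w_1,\dots,w_m\}=\big\{\big(p(E_j)e^{tE_j}\varphi_j(1)\big)_j:\ \deg p<m\big\}.
\]
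Choose a set $S$ of $m$ indices maximizing $|\det(\psi_j(n))_{j\in S,\,n\leq m}|$. By Cramer's rule and Lagrange interpolation, $W_m$ is the graph
\begin{equation}\label{eq_graph}
w(j)=\sum_{i\in S}M_{ji}w(i)\quad(j\notin S),\qquad|M_{ji}|=\frac{e^{h_j-h_i}}{|E_j-E_i|}\leq1 .
\end{equation}
Here, with $\chi^j:=1_S-1_{[1,j)}$,
\begin{equation}\label{eq_h}
\begin{aligned}
h_j&:=tE_j+\log|\varphi_j(1)|+\sum_{k\in S\setminus\{j\}}\log|E_j-E_k|\\
&\phantom{:}=tE_j+b_j+\sum_{k\neq j}\chi^j(k)\log|E_j-E_k| .
\end{aligned}
\end{equation}
Let $h_*=\min_Sh_i$, so that $h_j\leq h_*+C$ for $j\notin S$. Define
\[
S^+=\{j:h_j\geq h_*-\ell\}\supseteq S,\qquad S^-=\{j:h_j\leq h_*+\ell\}\supseteq S^c,\qquad S^0=S^+\cap S^- .
\]
By (\ref{eq_graph}), $M_{ji}$ is negligible unless $i,j\in S^0$. So the $j$-th coordinate vector is almost orthogonal to $W_m$ if $j\notin S^+$, and almost contained in $W_m$ if $j\notin S^-$. More precisely,
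\begin{equation}\label{eq_side}
\psi_j(n)\text{ is negligible if }j\notin S^+,\ n\leq m,\quad\text{or if }j\notin S^-,\ n>m .
\end{equation}

The key estimate says that $S$ is bounded by a Lipschitz curve in the plane of the points $(E_j,j/t)$, down to very small scales.

\begin{lemma}\label{lem_lip}
There is a constant $A$ such that $i-j\leq A(t|E_i-E_j|+\ell_1)$ for all $i\in S^+$ and $j\in S^-$.
\end{lemma}

\begin{proof}
Let $Z(\Delta)$ be the maximum of $\ell_1$ and of all differences $i-j$ with $i\in S^+$, $j\in S^-$ and $|E_i-E_j|\leq\Delta$. Take such a pair with $i-j\geq\ell_1$. We have $\chi^j=\chi^i+1_{[j,i)}$. So (\ref{eq_h}), (\ref{eq_pot}) and Lemma \ref{lem_deriv} give
\begin{multline*}
2\ell\geq h_j-h_i=(i-j)(L(E_j)+o(1))+t(E_j-E_i)\\
+\sum_{k\neq i,j}\chi^i(k)\log\Big|\frac{E_j-E_k}{E_i-E_k}\Big|+O(\ell^2).
\end{multline*}
Suppose $\chi^i(k)\neq0$. If $k<i$, then $k\in S^-$, and we compare $k$ with $i$. If $k\geq i$, then $k\in S^+$, and we compare $k$ with $j$. In both cases
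\[
|k-i|\leq Z(|E_k-E_i|+\Delta).
\]

Let $\ell_1/t\leq\Delta\leq\Delta_0$, where $\Delta_0$ is small. Estimate the terms with $|E_k-E_i|\leq2\Delta$ by (\ref{eq_near}). A term with $\eta\leq|E_k-E_i|\leq2\eta$ and $\eta\geq2\Delta$ is at most $C\Delta/\eta$, and (\ref{eq_count}) bounds the number of such terms. With $C$ independent of $\Delta_0$, we obtain
\[
Z(\Delta)\leq Ct\Delta+\frac{C\,Z(3\Delta)}{|\log\Delta|^2}+C\Delta\sum_{\eta=2\Delta,4\Delta,\dots}\frac{\kappa(\eta)Z(3\eta)}\eta .
\]
Let $A'=\sup_{\Delta\geq\ell_1/t}Z(\Delta)/(t\Delta)$, which is finite. In the sum, use $Z(3\eta)\leq3A't\eta$ for $\eta\leq\Delta_0$ and $Z\leq N$ for $\eta>\Delta_0$. The bound $Z\leq N$ also handles $\Delta\geq\Delta_0$. It follows that
\[
A'\leq C/\Delta_0+CA'|\log\Delta_0|^{-2}.
\]
For small fixed $\Delta_0$ this bounds $A'$ by a constant. The lemma follows because $Z$ is non-decreasing.
\end{proof}

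Let $\gamma(E)$ be the maximum of $0$ and of the numbers $i-At|E-E_i|$ with $i\in S^+$. Then $\gamma$ is $At$-Lipschitz with values in $[0,N]$, and
\begin{equation}\label{eq_curve}
j\in S^+\ \Rightarrow\ j\leq\gamma(E_j),\qquad j\in S^-\ \Rightarrow\ j\geq\gamma(E_j)-A\ell_1 .
\end{equation}

\begin{lemma}\label{lem_hydro}
One has $\gamma=m+t\rho+o(t)$ uniformly on $\Sigma$. In particular, $\rho$ is Lipschitz on $\Sigma$. With $\chi=1_S-1_{[1,m]}$, one has weakly
\begin{equation}\label{eq_weak}
\frac1t\sum_k\chi(k)\delta_{E_k}\to\rho\,\nu,\qquad\frac1t\sum_k\chi(k)g_k\delta_{E_k}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Take any sequence of times $t\to\infty$, points of $\Omega$, and indices $m\in I_0$. After passing to a subsequence, $(\gamma-m)/t$ converges uniformly on $\mathcal E$ to a Lipschitz function $\tilde\rho$. By (\ref{eq_curve}), $S$ agrees on an energy window of length $\epsilon$ with an initial segment of $[1,N]$, except within an index interval of length $C\epsilon t$. A partition of unity and Lemma \ref{lem_law} therefore give (\ref{eq_weak}) with $\tilde\rho$ in place of $\rho$. Since $|S|=m$, we have $\int\tilde\rho\ud\nu=0$. It remains to show that $f:=\tilde\rho-\rho$ vanishes on $\Sigma$.

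By (\ref{eq_h}), (\ref{eq_near}), (\ref{eq_pot}) and Lemma \ref{lem_deriv}, uniformly in $j$,
\[
\frac{h_j-m\zeta}t=E_j+\int\log|E_j-E'|\,\tilde\rho(E')\ud\nu(E')-\frac{j-m}tL(E_j)+o(1).
\]
Let $E_+,E_-\in\Sigma$ satisfy $f(E_+)>0>f(E_-)$. Then $\tilde\rho(E_+)>-\Lambda/4$ and $\tilde\rho(E_-)<\Lambda/4$. So $[1,N]$ leaves room below $\gamma(E_+)$ and above $\gamma(E_-)$. By (\ref{eq_law}) and (\ref{eq_curve}), there are $i\in S$ and $j\notin S$ with
\[
\Big(E_i,\frac{i-m}t\Big)\to(E_+,\tilde\rho(E_+)),\qquad\Big(E_j,\frac{j-m}t\Big)\to(E_-,\tilde\rho(E_-)).
\]
Use $h_j\leq h_i+C$ and subtract (\ref{eq_rho}). The result is $u(E_-)\leq u(E_+)$, where
\[
u(E)=\int\log|E-E'|f(E')\ud\nu(E')-L(E)f(E).
\]
Since $f$ has mean zero, this implies $\int uf\ud\nu\geq0$. But $-\int uf\ud\nu$ is the form (\ref{eq_form}). Hence $f=0$ on $\Sigma$.
\end{proof}

For a bulk index $j$ put $y_j=j-t\rho(E_j)$. By (\ref{eq_side}), (\ref{eq_curve}) and Lemma \ref{lem_hydro}, for each $\epsilon>0$ and all $m\in I_0$,
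\begin{equation}\label{eq_position}
\psi_j(n)\text{ is negligible if }n\leq m\leq y_j-\epsilon t\quad\text{or}\quad n>m\geq y_j+\epsilon t .
\end{equation}
In this sense the $j$-th soliton travels with velocity $-\rho(E_j)$.

\subsection{Non-degeneracy of the shear}
Since $\rho$ is Lipschitz on $\Sigma$ and $\nu$ has no atoms, the function
\[
D(E):=1-\int\frac{\rho(E)-\rho(E')}{E-E'}\ud\nu(E')
\]
is continuous on $\Sigma$. Formally, (\ref{eq_rho}) says that $D=L\rho'$.

\begin{lemma}\label{lem_D}
The function $\rho$ is non-decreasing on $\R$, and $D>0$ on $\Sigma$.
\end{lemma}

\begin{proof}
For the first claim we use a nodal domain argument, as in the Rad\'o--Kneser--Choquet theorem. For $s\in\R$, the equations (\ref{eq_thouless}) and (\ref{eq_rho}) give
\[
u(z):=L(z)(\rho(z)-s)=\re z+\int\log|z-E'|\,(\rho(E')-s)\ud\nu(E')+\mathrm{const}.
\]
Thus $u$ is continuous, subharmonic where it is positive, and superharmonic where it is negative. By the maximum principle, all components of $\{u>0\}$ and $\{u<0\}$ are unbounded. At infinity, $u=\re z+O(\log|z|)$ and its horizontal derivative tends to $1$. So each component of $\{u>0\}$ contains all large positive reals, and each component of $\{u<0\}$ contains all large negative reals.

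Suppose $\rho(E)>s>\rho(E'')$ with $E<E''$. Then a path in $\{u>0\}$ joins $E$ to a large positive number, and a path in $\{u<0\}$ joins $E''$ to a large negative number. Since $u(\bar z)=u(z)$, both paths can be taken in the closed upper half-plane. There they must meet, which is impossible. Hence $\rho$ is non-decreasing.

Now fix $E_0\in\Sigma$, translate it to $0$, and take $s=\rho(0)$. The function $k(e)=(\rho(e)-\rho(0))/e$ is non-negative on $\R\setminus\{0\}$ and bounded on $\Sigma\setminus\{0\}$. For $\eta>0$,
\begin{align*}
L_0\eta\,(k(\eta)+k(-\eta))&\leq u(\eta)-u(-\eta)\\
&=2\eta D(0)+\int\Big(2\eta-|e|\log\Big|\frac{|e|+\eta}{|e|-\eta}\Big|\Big)k(e)\ud\nu(e).
\end{align*}
The bracket is at most $2\eta$, and it is strictly negative for $|e|>\eta$. Suppose $D(0)\leq0$. Then $L_0k(\pm\eta)\leq2\int_{|e|<\eta}k\ud\nu$. Choose $\eta_0$ with $2\nu((-\eta_0,\eta_0))<L_0$ and take the supremum over $\pm\eta\in\Sigma\cap(-\eta_0,\eta_0)$. We find that $k=0$ on this set. The displayed inequality with $\eta<\eta_0$ then forces $k=0$ $\nu$-a.e. So $D(0)=1$, a contradiction.
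\end{proof}

Extend $D$ to a positive continuous function on $\mathcal E$.

\subsection{The derivative of the flow}
Define
\[
\Theta:=\sum_jg_jD(E_j)\,\psi_j\psi_j^T .
\]
This matrix is symmetric, has norm at most $C$, and commutes with $J(t)$. We also put
\[
\varepsilon_m:=\sum_j|\psi_j(m)|\big(V_j/t+1_{\{j\text{ is not a bulk index}\}}\big).
\]
Since $\sum_m|\psi_j(m)|\leq\sqrt N$, Lemma \ref{lem_deriv} shows that the mean of $1_\Omega\varepsilon_m$ over $(x,\omega,m)$ is at most $\ell^C/\sqrt N$.

\begin{prop}\label{prop_shear}
On $\Omega$, for all $m\in I_0$ with $c_m(t)\geq1/N$,
\[
\Big(\sum_{n>m}\Theta_{nm}^2\Big)^{1/2}\leq\frac{\Vert K(t)\delta_m\Vert}t+C\varepsilon_m+o(1).
\]
\end{prop}

\begin{proof}
Keep $S$ fixed, and write $w=w_m$ and $\theta_j=\partial h_j$. By (\ref{eq_graph}), $\partial M_{ji}=M_{ji}(\theta_j-\theta_i-r_{ji})$. Differentiating the graph equation gives
\begin{equation}\label{eq_tangent}
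\partial w-\theta w+\xi\in W_m,\qquad\xi(j)=1_{\{j\notin S\}}\sum_{i\in S}M_{ji}r_{ji}w(i),
\end{equation}
where $(\theta w)(j)=\theta_jw(j)$. The left side of the proposition is the distance from the vector $(g_jD(E_j)w(j))_j$ to $W_m$. So it suffices to examine the three terms in (\ref{eq_tangent}).

\emph{The term $\partial w$.} Let $\Phi$ be the orthogonal matrix with columns $\varphi_j$. Then $w=\Phi^TQ\delta_m$, and $\partial w=\Phi^TQK(t)\delta_m-\Phi^T(\partial\Phi)w$. Hence $\Vert\partial w\Vert\leq\Vert K(t)\delta_m\Vert+t\varepsilon_m$.

\emph{The term $\xi$.} Only pairs $i,j\in S^0$ contribute more than a negligible amount. If $|E_i-E_j|\leq\ell_1/t$, Lemma \ref{lem_lip} gives $|i-j|\leq2A\ell_1\leq\ell_2$. These pairs contribute at most $\sum_i|w(i)|V_i\leq t\varepsilon_m$ to $\Vert\xi\Vert$.

By the same lemma and (\ref{eq_count}), an energy window of length $\ell_1/t$ contains at most $C\ell_1(\log N)^{-4}$ of the $E_i$ with $i\in S^0$. For the remaining pairs use $|M_{ji}r_{ji}|\leq C/|E_i-E_j|$ and sum over such windows. All row and column sums are at most $Ct(\log N)^{-3}$. By Schur's test, $\Vert\xi\Vert\leq t\varepsilon_m+o(t)$.

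\emph{The term $\theta w$.} By (\ref{eq_h}),
\[
\theta_j=tg_j+\partial b_j+\sum_{k\neq j}\chi^j(k)\frac{g_j-g_k}{E_j-E_k},
\]
and in particular $|\theta_j|\leq N^C$. For $j\notin S^0$, the entry $w(j)=\psi_j(m)$ is negligible. This is (\ref{eq_side}) if $j\notin S^+$. If $j\notin S^-$, it follows from (\ref{eq_side}), the eigenvalue equation at site $m+1$, and $c_m(t)\geq1/N$.

Let $j\in S^0$. By Lemma \ref{lem_lip}, $\chi^j(k)\neq0$ implies $|k-j|\leq A(t|E_j-E_k|+\ell_1)$. So $\partial b_j$ and the terms with $|E_j-E_k|\leq\ell_1/t$ together contribute at most $V_j$. By (\ref{eq_count}) and dyadic summation, the terms with $\ell_1/t\leq|E_j-E_k|\leq\eta$ contribute at most $Ct|\log\eta|^{-3}$, for $\eta\leq1/2$. In particular $|\theta_j|\leq Ct+V_j$, which suffices if $j$ is not a bulk index.

If $j\in S^0$ is a bulk index, then $j=m+t\rho(E_j)+o(t)$ by (\ref{eq_curve}) and Lemma \ref{lem_hydro}. By (\ref{eq_weak}) and Lemma \ref{lem_law}, the measure $t^{-1}\sum_k\chi^j(k)\delta_{E_k}$ is weakly close to $(\rho-\rho(E_j))\nu$. The same measure with weights $g_k$ is weakly close to zero. Both statements are uniform in $j$. They evaluate the terms with $|E_j-E_k|>\eta$ for each fixed $\eta$. Letting $\eta\to0$, we obtain
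\[
|\theta_j-tg_jD(E_j)|\leq V_j+o(t).
\]
Inserting these estimates in (\ref{eq_tangent}) and dividing by $t$ proves the proposition.
\end{proof}

\section{Wrapping up}\label{sec_end}

We now prove Theorem \ref{thm_main}. The substitution $(v,t)\mapsto(-v,-t)$ preserves (\ref{eq_toda}) and the hypotheses. So it suffices to derive a contradiction from (\ref{eq_assume}). Below, $\Ex$ includes the average over $m\in I_0$.

Since $c^*>0$ a.e., we have $c_m(t)\geq1/N$ with probability tending to one. As $\Theta$ is bounded, Propositions \ref{prop_slow} and \ref{prop_shear} give $\Ex\sum_{n>m}\Theta_{nm}^2\to0$. By symmetry of $\Theta$, the same holds for the sum over $n<m$ with $n\in I_0$.

To treat $n\notin I_0$, apply (\ref{eq_position}) at the endpoints of $I_0$. By (\ref{eq_law}), at most $C\epsilon N$ indices $j$ are not in the bulk or have $y_j$ within $\epsilon t$ of an endpoint. Their contribution to $\Theta$ has squared Hilbert--Schmidt norm at most $C\epsilon N$. Every other $\psi_j$ is negligible either on $I_0$ or on its complement, apart from one boundary site. Since $\epsilon$ is arbitrary,
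\begin{equation}\label{eq_diag}
\Ex\Vert\Theta\delta_m-\Theta_{mm}\delta_m\Vert^2\to0 .
\end{equation}
The $(m+1,m)$ entry of $[J(t),\Theta]=0$ now gives $c_m(t)(\Theta_{m+1,m+1}-\Theta_{mm})\to0$ in probability. Using $c^*>0$ again, we get $\Theta_{m+i,m+i}-\Theta_{mm}\to0$ in probability for each fixed $i$.

Let $f\geq0$ be continuous and put $f^*(y)=f(H^*_y)_{00}$, so that $\int f^*\ud y=\int f\ud\nu$. Then $f(J(t))_{mm}-f^*(x+m\alpha)\to0$ in probability. By (\ref{eq_diag}),
\[
\Ex\big(\Theta^2f(J(t))\big)_{mm}=\Ex\big[\Theta_{mm}^2f^*(x+m\alpha)\big]+o(1).
\]
Since $\Theta_{mm}$ varies slowly in $m$, we may replace $f^*$ here by its Birkhoff average of any fixed length. The ergodic theorem then yields
\begin{equation}\label{eq_factor}
\Ex\big(\Theta^2f(J(t))\big)_{mm}=\Ex(\Theta^2)_{mm}\int f\ud\nu+o(1).
\end{equation}

We test (\ref{eq_factor}) at the top $E_{\max}$ of the spectrum, where the eigenvalues can hardly move. With $e$ the direction of $\partial$, we have for all real $s$
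\[
E_j+sg_j-Cs^2\leq\langle\varphi_j,J(x+se,\omega)\varphi_j\rangle\leq E_{\max}+CN^{-3}.
\]
Hence $g_j^2\leq C(E_{\max}-E_j+CN^{-3})$. Choose $f$ supported in $[E_{\max}-\epsilon,\infty)$ with $\int f\ud\nu=1$. Then $\Theta^2f(J(t))\leq C\epsilon f(J(t))$ for large $t$, and (\ref{eq_factor}) gives $\limsup\Ex(\Theta^2)_{mm}\leq C\epsilon$. Therefore
\[
\Ex(\Theta^2)_{mm}\to0 .
\]

On the other hand, (\ref{eq_position}) and the choice of $\Lambda$ show that, on $\Omega$, $\psi_j$ is negligible outside $I_0$ for all $j\in I_1$. Thus
\[
\sum_{m\in I_0}(\Theta^2)_{mm}=\sum_jg_j^2D(E_j)^2\Vert1_{I_0}\psi_j\Vert^2\geq\tfrac12\big(\min_{\mathcal E}D\big)^2\sum_{j\in I_1}g_j^2 ,
\]
and the minimum is positive by Lemma \ref{lem_D}. This applies to each of the $d$ partial derivatives, so $\mathcal D_N\to0$ along our sequence. That contradicts Proposition \ref{prop_drude}, and hence (\ref{eq_assume}) is impossible.

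Finally, suppose $\Vert H_x(t_k)-H_x\Vert\to0$ for some $x$ and $|t_k|\to\infty$. The orbit of $x$ is dense, so $c(\cdot,t_k)\to c$ and $v(\cdot,t_k)\to v$ uniformly. As $c>0$, this produces a limit point of the kind just excluded. This proves (\ref{eq_noreturn}). An almost periodic function returns arbitrarily close to its initial value at arbitrarily large times, so $t\mapsto H_x(t)$ is not almost periodic. \qed

\end{document}
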